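\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title{Automatic smoothness for strongly ergodic groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ergodic \'etale Lie groupoid is strongly ergodic if and only if every measurable map which sends its orbits into orbits of another \'etale Lie groupoid is piecewise $C^\infty$. No homogeneity, hyperbolicity or invariant measure is assumed. It follows that orbit equivalences between strongly ergodic smooth actions are piecewise diffeomorphisms, so that the dimension is a measure-theoretic invariant. We also deduce that a measurable invariant Riemannian metric of a strongly ergodic groupoid is smooth on an open set of full measure, and that no smooth action generates a universal countable Borel equivalence relation.
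\end{abstract}
\maketitle

\section{Introduction}

Two facts express the robustness of Lie groups: a near-homomorphism between compact Lie groups is close to a homomorphism \cite{GKR}, and a measurable homomorphism is smooth. Zung \cite{Zung} extended the first fact to proper Lie groupoids, and thereby proved Weinstein's linearization conjecture. Other proofs followed \cite{CS}, and del Hoyo and Fernandes \cite{dHF} derived linearization from the existence of a compatible smooth metric. The second fact fails for groupoids. By Dye's theorem \cite{Dye}, minimal translations of tori of all dimensions have isomorphic measured groupoids. In this paper we determine exactly for which ergodic \'etale Lie groupoids it survives. As an application, we show that for these groupoids a measurable invariant metric already yields a smooth one on an open set of full measure.

We work with the following data.

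i) Two second countable \'etale Lie groupoids $\cG\rightrightarrows M$ and $\cH\rightrightarrows N$ of class $C^\infty$, with $\dim M\ge1$. The spaces of arrows need not be Hausdorff. The orbit relation of such a groupoid is the union of the graphs of countably many diffeomorphisms between open sets, given by bisections. The main examples are smooth actions of countable groups, and holonomy groupoids of foliations restricted to complete transversals.

ii) The Lebesgue measure class of $M$, represented by a probability measure $\mu$. Measurable sets $A_i\subset M$ are \emph{asymptotically invariant} if $1_{A_i}\circ g-1_{A_i}\to0$ in measure on the domain of each bisection $g$. The groupoid is \emph{strongly ergodic} if this forces $\mu(A_i)(1-\mu(A_i))\to0$ \cite{Schmidt}.

iii) An \emph{orbit map}, that is, a measurable map $\phi$ from a subset of $M$ of positive measure to $N$ which, after a null set is discarded, sends points in the same $\cG$-orbit to points in the same $\cH$-orbit.

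We call $\phi$ \emph{piecewise smooth} if almost all of its domain is covered by countably many measurable sets, on each of which $\phi$ is the restriction of a $C^\infty$ map defined on an open set. Then $\phi$ has a well-defined derivative $D\phi$ almost everywhere. Measurable pieces cannot be avoided, because an orbit map can be composed with any measurable choice of arrows of $\cH$.

\begin{thm}\label{thm:main}
An ergodic \'etale Lie groupoid $\cG$ is strongly ergodic if and only if every orbit map from $\cG$ to every \'etale Lie groupoid is piecewise smooth.
\end{thm}

Strong ergodicity holds for every action which preserves a finite volume and has a spectral gap, in particular for all ergodic actions of Kazhdan groups preserving a finite volume. It also holds for $SL_d(\bbZ)$ acting on $\mathbb T^d$, $d\geq2$, and for many actions of free groups on tori, spheres and other homogeneous spaces; see \cite{Bekka,BIS}. Theorem \ref{thm:main} applies to measurable conjugacies and factor maps of such actions. It also applies to their measurable invariant plane fields, tensors and connections, since these are orbit maps to natural bundles over $M$.

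A \emph{stable orbit equivalence} between ergodic groupoids is a measure class preserving isomorphism between restrictions of their orbit relations to sets of positive measure.

\begin{cor}\label{cor:OE}
If $\cG$ is strongly ergodic, then every stable orbit equivalence between $\cG$ and an ergodic $\cH$ is, on countably many measurable pieces, the restriction of a diffeomorphism between open sets. In particular $\dim M=\dim N$, and its derivative intertwines the derivatives of corresponding bisections.
\end{cor}

Thus the codimension of a strongly ergodic foliation can be read from its measured leaf space. The derivative also detects whether an orbit map is trivial.

\begin{thm}\label{thm:zero}
Let $\cG$ be strongly ergodic. An orbit map with $D\phi=0$ almost everywhere sends almost all points into one orbit. Hence, if $\cG$ preserves no proper nonzero measurable subbundle of $TM$ and $\dim N<\dim M$, then every orbit map is of this kind. The orbit relation of an \'etale Lie groupoid is never a universal countable Borel equivalence relation.
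\end{thm}

Our last result leads back to proper groupoids.

\begin{thm}\label{thm:metric}
Let $\cG$ be strongly ergodic, and suppose that it preserves a measurable Riemannian metric. Then this metric agrees almost everywhere with a smooth invariant metric on an open invariant set $U$ of full measure. If all orbits are dense, then $U=M$. If $M$ is connected and $\cG$ comes from a group action preserving a finite smooth volume, then $U=M$ is a compact homogeneous Riemannian manifold.
\end{thm}

So the $1$-jets of $\cG|_U$ lie in the proper Lie groupoid of linear isometries of $TU$, and the exponential map linearizes the action of each isotropy group of $\cG|_U$.

The closest earlier results are due to Ioana \cite{Ioana1,Ioana2}. He described homomorphisms and orbit equivalences for strongly ergodic translation actions of dense subgroups of locally compact groups, and for related actions on homogeneous spaces. His conclusions are algebraic, and so more precise than ours, but the actions must be homogeneous. Rigidity of orbit relations of higher rank lattices comes from cocycle superrigidity \cite{Zimmer,AK}. Regularity of measurable conjugacies is known for certain higher rank abelian actions \cite{KRH} and certain locally nondiscrete analytic groups \cite{Rebelo}. The problem of smoothing a measurable invariant metric is due to Zimmer. It is treated in \cite{BFH} for lattices and in \cite{T} for Kazhdan groups. The point of Theorem \ref{thm:metric} is that it needs no hypothesis on a group and no invariant measure.

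Like Zung's proof, ours rests on averaging over the arrows at a point. In place of a normalized Haar system we use a reversible random walk with a spectral gap. Suppose that $\phi$ is badly approximated by polynomials at small scales. Magnifying the error gives a random function on each tangent space, whose law is invariant under translations and under the derivative cocycle. We show that this function is a polynomial, which is a contradiction. In the directions contracted by the walk we use a version of the Hopf argument. In the remaining directions the Lyapunov exponents vanish, and we apply the spectral gap to the product of two magnifications at very different scales. Since $\phi$ is only measurable, all estimates are in measure, and a separate argument turns them into estimates almost everywhere.

Improving an approximation by magnification and compactness is a classical scheme of regularity theory, going back to De Giorgi. Random magnifications are modelled on those of Furstenberg and Hochman in fractal geometry. The use of a product recalls the tensor square arguments of Bekka and Popa.

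Section 2 sets up the random walk. Theorem \ref{thm:main} is proved in Section 3, and the other statements in Section 4.

\section{The averaging process}

Let $\cG$ be strongly ergodic and let $\phi$ be an orbit map. Put $V=\bbR^d$, where $d=\dim M$, and $W=\bbR^{\dim N}$. Lebesgue measure is written $|\cdot|$.

\subsection{A reversible random walk}

Choose a set $X_0$ of positive measure in the domain of $\phi$ such that $X_0$ and $\phi(X_0)$ lie in compact parts of charts. We regard them as bounded subsets of $V$ and $W$. The set $X_0$ can be taken inside any given set of positive measure. The restricted orbit relation is strongly ergodic, as one sees by pulling sets back under a measurable retraction $M\to X_0$ along the orbits.

Up to null sets, this relation is covered by the graphs of countably many \emph{moves}. A move consists of a measurable set $D_g\subset X_0$, a bisection $g$ of $\cG$ defined near $\overline{D_g}$ with $gD_g\subset X_0$, and a bisection $h_g$ of $\cH$ defined near $\overline{\phi(D_g)}$, such that
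\[
\phi\circ g=h_g\circ\phi\quad\text{on }D_g .
\]
We denote the move by $g$. It has an obvious inverse. The next lemma is a variant of results of \cite{Marrakchi,LVZ}, with the same maximality argument.

\begin{lem}\label{lem:gap}
There are $X\subset X_0$ of positive measure, a finite symmetric set $S$ of moves and $c>0$ such that
\[
\partial_XA:=\sum_{g\in S}|\{x\in A\cap D_g: gx\in X\setminus A\}|\ \ge\ c|A|
\]
for all $A\subset X$ with $|A|\le|X|/2$.
\end{lem}

\begin{proof}
Normalize $|X_0|=1$. Strong ergodicity gives $S$ and $c$ with $\partial_{X_0}A>c$ whenever $1/10\le|A|\le9/10$. The sets with $|A|\le1/10$ and $\partial_{X_0}A\le c|A|$ form a family closed under increasing unions. Let $A_*$ be maximal in it modulo null sets, and put $X=X_0\setminus A_*$. If $A\subset X$ violates the assertion, then $\partial_{X_0}(A\cup A_*)\le c|A\cup A_*|$. By maximality $1/10<|A\cup A_*|\le6/10$, contrary to the choice of $c$.
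\end{proof}

From now on $|X|=1$, and $D_g$ is replaced by $D_g\cap X\cap g^{-1}X$. We restrict $\phi$ to $X$ and extend it by zero to $V$. Let $R\ge2$ bound the norms of the derivatives of all $g^{\pm1}$ and $h_g^{\pm1}$, $g\in S$, near the sets where they are used.

From $x\in D_g$ make the move $g$ with probability $\min(1,|\det Dg(x)|)/(2\#S)$. With the remaining probability make the identity move. This walk is reversible for Lebesgue measure on $X$, and its averaging operator $\Pi$ is positive semidefinite. By Lemma \ref{lem:gap} and Cheeger's inequality for reversible chains \cite{LS}, $\Pi$ has norm $\gamma<1$ on the functions of mean zero in $L^2(X)$. In particular, for $f_i:X\to[0,1]$,
\begin{equation}\label{eqn:const}
f_i\circ g-f_i\to0\text{ in measure on every }D_g\ \Longrightarrow\ f_i-\textstyle\int f_i\to0\text{ in measure.}
\end{equation}

\subsection{Two invariant subbundles}

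Let $(x_n)_{n\in\bbZ}$ be the stationary walk, recorded together with its moves. It is ergodic. Given $x_0$, the future and the reversed past are independent and have the same law. Put
\[
A(g,x)=\big(Dg(x),Dh_g(\phi(x))\big)\in GL(V)\times GL(W),
\]
and let $A_n=(\alpha_n,\beta_n)$ be the product from time $0$ to time $n$. By the Oseledets theorem $V=E^s\oplus E^{cu}$, where
\[
E^s=\{v:\lim_{n\to\infty}\tfrac1n\log|\alpha_nv|<0\},\qquad
E^{cu}=\{v:\lim_{n\to\infty}\tfrac1n\log|\alpha_{-n}v|\le0\}.
\]
The first space depends on the future and the second on the past. There is a similar splitting of $W$ for $\beta$.

Condition on $x_0=x$. Let $H_x\subset V$ be the smallest subspace which contains $E^s$ almost surely. Let $F_x\subset W$ be the space of those $\xi$ for which $\lim\frac1n\log|\beta_n\xi|\le0$ almost surely.

\begin{lem}\label{lem:bundles}
The bundles $H$ and $F$ are invariant under the moves, and all Lyapunov exponents on $V/H$ and on $F$ are zero. For almost every $x$, the spaces $E^s$ of a sequence of independent futures almost surely span $H_x$, and the spaces $E^{cu}$ of a sequence of independent pasts almost surely span $V$.
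\end{lem}

\begin{proof}
Conditioning on the first move gives one inclusion for invariance, and the inverse move gives the other. The exponents on $F$ are nonpositive. Those on $V/H$ are nonnegative, because $E^{cu}$ maps onto $V/H$. In each case their sum is the mean of $\log|\det|$ for one step in orthonormal frames. This bounded function changes sign under reversal, so the sum is zero.

The assertion on $E^s$ follows from the definition of $H_x$. Each $E^{cu}$ contains the stable space of the reversed past. So the span of the spaces $E^{cu}$ contains $H_x$, and it also contains a complement of some $E^s\subset H_x$.
\end{proof}

Choose measurable orthonormal frames of $V/H$ and $F$. They give a cocycle $\bar A$ with values in $GL_q\times GL_{q'}$ such that almost surely $\|\bar A_n^{\pm1}\|\le e^{o(n)}$.

\subsection{Limits of almost equivariant maps}

Let $GL(V)\times GL(W)$ act continuously on a Polish space $\cZ$. Call a sequence of measurable maps $Z_i:X\to\cZ$ \emph{almost equivariant} if their laws are tight and
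\[
\operatorname{dist}\big(Z_i(gx),A(g,x)Z_i(x)\big)\to0\quad\text{in measure on each }D_g .
\]
Along a subsequence, the law of $(x,Z_i(x))$ converges to a measure $dx\,dm_x(u)$. Since the first marginal is fixed, the convergence holds against bounded functions which are measurable in $x$ and continuous in $u$. It follows that $m_{gx}=A(g,x)_*m_x$. We call $(m_x)$ a \emph{limit} of $(Z_i)$. If almost every $m_x$ is a point mass, the subsequence converges in measure.

\begin{lem}\label{lem:nonrandom}
Let $(m_x)$ be such a limit. Let $GL_q\times GL_{q'}$ act continuously on a Polish space $\cY$, and let $\Phi:X\times\cZ\to\cY$ be measurable, with
$\Phi(gx,A(g,x)u)=\bar A(g,x)\Phi(x,u)$ almost surely. Then $\Phi(x,\cdot)$ is $m_x$-almost surely constant for almost every $x$.
\end{lem}

\begin{proof}
Let $f$ be measurable on $X\times\cZ$, with $|f|\le1$ and $\int f(x,u)\,dm_x(u)=0$. Define a function on paths of length $2n$ by
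\[
K=\int f(x_0,u)\,f(x_{2n},A_{2n}u)\,dm_{x_0}(u).
\]
We claim that
\begin{equation}\label{eqn:K}
\bbE K^2\le16\gamma^{2n}.
\end{equation}
By approximation in $L^2$ and recentering, we may assume that $f$ is continuous in $u$, with $|f|\le2$. Put $f_i(x)=f(x,Z_i(x))$. Then $f_i\to0$ weakly, and $f_i(x_0)f_i(x_{2n})\to K$ weakly on the space of paths. The spectral gap, applied to the product $f_if_j$, gives
\[
\bbE\big[f_i(x_0)f_i(x_{2n})\,f_j(x_0)f_j(x_{2n})\big]
=\langle\Pi^{2n}(f_if_j),f_if_j\rangle\le16\gamma^{2n}+\Big(\int f_if_j\Big)^2 .
\]
Letting $j\to\infty$ and then $i\to\infty$ proves (\ref{eqn:K}).

Suppose that the lemma fails. Then there is a continuous $\psi:\cY\to[0,1]$ such that $\psi(\Phi)$ has positive variance under $m_x$ for a set of $x$ of positive measure. By continuity there are $c,\eta>0$ and a set $X_1$ of positive measure such that the $m_x$-covariance of $\psi(\Phi)$ and $\psi(b\Phi)$ is at least $c$ when $x\in X_1$ and $\|b-1\|\le\eta$. Take for $f$ the function $\psi(\Phi)$ minus its $m_x$-mean. Then $K\ge c$ on the event
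\[
\Omega_n=\{x_0\in X_1,\ \|\bar A_{2n}-1\|\le\eta\}.
\]

Fix $\epsilon>0$. For large $n$, with probability at least $|X_1|/2$, a path of length $n$ ends in $X_1$ and has $\|\bar A_n^{\pm1}\|\le e^{\epsilon n}$. The matrices satisfying this bound can be divided into at most $e^{C\epsilon n}$ cells such that $\|b'b^{-1}-1\|\le\eta$ for $b,b'$ in the same cell. Here $C$ depends only on $q,q'$. Seen from its midpoint, a path of length $2n$ is a pair of conditionally independent paths of length $n$, and $\bar A_{2n}=b'b^{-1}$, where $b,b'$ are their matrices. The Cauchy--Schwarz inequality now gives $\Prob(\Omega_n)\ge\frac14|X_1|^2e^{-C\epsilon n}$. For small $\epsilon$ this contradicts (\ref{eqn:K}).
\end{proof}

\section{Proof of smoothness}

For $\kappa>0$ consider the following property.
\begin{itemize}
\item[$(\mathrm T_\kappa)$] Almost every $y\in X$ is a density point of a set on which $\phi(z)=Q_y(z)+O(|z-y|^\kappa)$, for some polynomial $Q_y$.
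\end{itemize}
We establish it for all $\kappa$ by the following induction.

\begin{prop}\label{prop:step}
Let $k\ge0$ be an integer. If $(\mathrm T_\kappa)$ holds for $0<\kappa<k$, then it holds for $0<\kappa<k+1$.
\end{prop}

Fix $k$ and assume the hypothesis, which is empty when $k=0$. Constants $C$ may depend on $k$, $X$ and $S$.

\subsection{Polynomial approximation in measure}

Let $\cP$ be the space of polynomial maps $V\to W$ of degree at most $k$. We use the Remez inequality in the following form. If $P\in\cP$ and $|P|\le\lambda$ on a proportion $\eta$ of $B(y,r)$, then $|D^jP|\le C(\eta,K)\lambda r^{-j}$ on $B(y,Kr)$. For $y\in V$ and $r\le1$ put
\[
s(y,r,\lambda)=\sup_{P\in\cP}\frac{|\{z\in X\cap B(y,r):|\phi(z)-P(z)|<\lambda\}|}{|B(y,r)|},
\]
\[
b(r,\lambda)=\int_X(1-s(y,r,\lambda))\,dy .
\]
Write $\av$ for an average. Let $U$ be a ball of radius $r$, or the image of a small such ball under a move. By Fubini's theorem, for $P\in\cP$ and $L\ge1$,
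\begin{equation}\label{eqn:sub}
\frac{|\{z\in X\cap U:|\phi-P|<\lambda\}|}{|U|}\le\av_U s(\cdot,r/L,\lambda)+\frac CL .
\end{equation}
Integrating and using the density theorem, we get
\begin{equation}\label{eqn:mono}
b(r/L,\lambda)\le b(r,\lambda)+C/L+o(1)\qquad(r\to0),
\end{equation}
uniformly in $L$ and $\lambda$. Also $b$ is nonincreasing in $\lambda$.

A sequence $(r_i,\lambda_i)\to(0,0)$ is \emph{admissible} if $k=0$, or if all limit points of $\log\lambda_i/\log r_i$ lie in $[k,k+1)$. At such scales the moves preserve polynomials.

\begin{lem}\label{lem:transport}
Almost every $y\in D_g$ has the following property. Let $(r_i,\lambda_i)$ be admissible, and let $P_i\in\cP$ satisfy $|\phi-P_i|<\lambda_i$ on a proportion of $B(y,r_i)$ bounded away from zero. Then there are $P_i^g\in\cP$ such that, uniformly on $B(y,Kr_i)$ for each fixed $K$,
\[
P_i\to\phi(y),\qquad h_g\circ P_i-P_i^g\circ g=o(\lambda_i).
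\]
\end{lem}

\begin{proof}
Let $y$ be a point of approximate continuity at which $(\mathrm T_\kappa)$ holds for all $\kappa<k$. For $k=0$ the $P_i$ are constants and the assertion is clear. For $k\ge1$ and $\epsilon>0$, we can take $Q_y\in\cP$, and the Remez inequality gives $D^j(P_i-Q_y)=O(r_i^{k-\epsilon-j})$. Hence the derivatives of order $k+1$ of $h_g\circ P_i\circ g^{-1}$ are $O(r_i^{-(k+1)\epsilon})$. Let $P_i^g$ be its Taylor polynomial at $gy$. The error is $O(r_i^{(k+1)(1-\epsilon)})$, which is $o(\lambda_i)$ for small $\epsilon$.
\end{proof}

\subsection{From a majority of points to almost all points}

A \emph{stage} is a quadruple $(r,\lambda,L,\tau)$ with $L$ large and $L^{1/3}\lambda\le\tau\le L^{2/3}\lambda$. Given a stage, write $s=s(\cdot,r,\lambda)$ and $s'=s(\cdot,r/L,L\lambda)$. Choose measurably $P_y\in\cP$ which attains $s(y)$ up to $1/L$, and put
\[
t(y)=|\phi(y)-P_y(y)|,\qquad
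\chi(y)=|s(y)-s'(y)|+\av_{B(y,Rr)}|s'-s'(y)| .
\]
The \emph{band} of the stage is $\{y\in X:\tau/(2R)\le t(y)\le\tau\}$. Its \emph{error} is the sum of $\|\chi\|_2^2$, the measure of the band, and $1/L$.

\begin{lem}\label{lem:stage}
Given $r,\lambda,L$ and an integer $J\geq1$, there are $0\le j<J$ and $\tau$ such that the stage $(L^{-j}r,L^j\lambda,L,\tau)$ has error at most $C(1/J+1/\log L)$.
\end{lem}

\begin{proof}
The integrals $\int_Vs(y,L^{-j}r,L^j\lambda)^2dy$ are uniformly bounded. So for some $j<J$ we have $\int(s'^2-s^2)\le C/J$. Rename the corresponding radius $r$. By (\ref{eqn:sub}),
\[
\av_{B(y,r)}(s'-s(y))^2\le\av_{B(y,r)}s'^2-s(y)^2+C/L .
\]
Integration gives $\av_{|v|\le r}\|s'(\cdot+v)-s\|_2^2\le\eta:=C(1/J+1/L)$. Comparing two translates of $s'$ with $s$ and averaging, we obtain $\|s'(\cdot+v)-s'\|_2^2\le C\eta$ for all $|v|\le r/2$. The triangle inequality extends this to $|v|\le Rr$. Thus $\|\chi\|_2^2\le C\eta$. Finally, the allowed values of $\tau$ give at least $C^{-1}\log L$ disjoint bands, and we choose the smallest.
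\end{proof}

Put $\delta=R^{-2d}/100$. The \emph{exceptional set} of a stage is
\[
E=\{y\in X:s(y)<1-\delta\ \text{ or }\ t(y)>\tau\}.
\]
Suppose that $s(y),s(z)\ge1-2\delta$ and $|y-z|\le r/2$. Then $P_y$ and $P_z$ are both within $\lambda$ of $\phi$ on half of $B(y,r/2)$. By the Remez inequality,
\begin{equation}\label{eqn:near}
|P_y(z)-P_z(z)|\le C\lambda .
\end{equation}
This has the following consequence, as $r\to0$:
\begin{equation}\label{eqn:E}
|E|\le C\big(b(r,\lambda)+1/L\big)+o(1).
\end{equation}
Indeed, $G=\{y\in X:s(y)\ge1-\delta\}$ satisfies $|X\setminus G|\le b/\delta$. For $y\in G$, (\ref{eqn:near}) shows that $G\cap\{t>\tau\}$ has density at most $2^d(1-s(y)+1/L)$ in $B(y,r/2)$. Integrate over $y\in G$. Then use the fact that $G$ fills half of $B(z,r/2)$ for all $z\in X$ outside a set of measure $2|X\setminus G|+o(1)$.

\begin{lem}\label{lem:majority}
Let $\cJ_i$ be finite sets of stages whose total errors tend to zero. Assume that every sequence of pairs $(r,\lambda)$ selected from the $\cJ_i$ is admissible. Let $E_i$ be the union of the exceptional sets of the stages in $\cJ_i$. If $|E_i|\le1/2$ for all $i$, then $|E_i|\to0$, and $\min_{\cJ_i}s\to1$ in measure on $X$.
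\end{lem}

\begin{proof}
It suffices to treat subsequences along which the total errors are summable. Then, for almost every $y$, we have $\max_{\cJ_i}\chi(y)\to0$, and $y$ eventually lies in no band. The pointwise estimates below hold for almost every $y\in D_g$, uniformly over the stages of $\cJ_i$.

We first show that $s(y)\le s(gy)+o(1)$. We may assume that $s(y)$ stays away from zero. Since $y$ is a density point of $D_g$, Lemma \ref{lem:transport} gives $|\phi-P_y^g|<2R\lambda$ at points of $X$ filling a proportion $s(y)-o(1)$ of $U=gB(y,r)$. We have $B(gy,r/R)\subset U\subset B(gy,Rr)$. By (\ref{eqn:sub}),
\[
s(y)\le\av_Us'+o(1)\le s(gy)+C\chi(gy)+o(1).
\]
The inverse move gives the opposite inequality. So (\ref{eqn:const}) applies to $\min_{\cJ_i}s$. This function is at least $1-\delta$ on half of $X$. Hence it is at least $1-2\delta$ outside a set $N_i$ with $|N_i|\to0$.

Next let $y,gy\notin N_i$. Then $P_y^g$ and $P_{gy}$ are both within $2R\lambda$ of $\phi$ on half of $B(gy,r/R)$. They therefore differ by at most $C\lambda$ at $gy$, and
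\[
t(gy)\le R\,t(y)+C\lambda .
\]
If $t(y)\le\tau$, then $t(y)<\tau/(2R)$ because $y$ is not in the band, and so $t(gy)\le\tau$. Thus the sets $T_i=\bigcup_{\cJ_i}\{t>\tau\}$ are asymptotically invariant. Since $|T_i|\le1/2$, (\ref{eqn:const}) gives $|T_i|\to0$.

Finally apply the maximal inequality and the density theorem. For $y\in X\setminus N_i$ outside a set of measure $o(1)$, the set $X\setminus(N_i\cup T_i)$ has density $1-o(1)$ in all the balls $B(y,r/L)$. At its points $z$ in such a ball, (\ref{eqn:near}) gives $|\phi(z)-P_y(z)|\le\tau+C\lambda<L\lambda$. So $\min_{\cJ_i}s'\to1$ in measure, and hence $\min_{\cJ_i}s\to1$ in measure. Together with $|T_i|\to0$, this proves the lemma.
\end{proof}

We use this lemma once with single stages and once with many.

\begin{lem}\label{lem:improve}
There is $\delta_1\in(0,1/2)$ with the following property. If $(r_i,\lambda_i)$ is admissible and $b(r_i,\lambda_i)\le\delta_1$, then $b(r_i/K_i,K_i'\lambda_i)\to0$ whenever $K_i,K_i'\to\infty$.
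\end{lem}

\begin{proof}
Apply Lemma \ref{lem:stage} with $L_i,J_i\to\infty$ so slowly that admissibility is kept and $L_i^{J_i+1}\le\min(K_i,K_i')$. By (\ref{eqn:mono}) and (\ref{eqn:E}), the exceptional sets have measure at most $C\delta_1+o(1)$, which is less than $1/2$ for small $\delta_1$. By Lemma \ref{lem:majority}, $b\to0$ along these stages. Now use (\ref{eqn:mono}) again.
\end{proof}

\begin{lem}\label{lem:ae}
Suppose that $b(r,r^\kappa)\to0$ as $r\to0$ for every $\kappa\in(k,k+1)$. Then $(\mathrm T_\kappa)$ holds for these $\kappa$.
\end{lem}

\begin{proof}
Choose $p>1$ and $\kappa_1$ with $p\kappa<\kappa_1<k+1$, and put $\rho_j=\exp(-p^j)$. Apply Lemma \ref{lem:stage} to $(\rho_j,\rho_j^{\kappa_1})$ with $L=e^{j^2}$ and $J=j^2$. We obtain stages with errors $O(j^{-2})$, radii $r_j=\rho_j^{1+o(1)}$, and $\lambda_j,\tau_j=\rho_j^{\kappa_1+o(1)}$. In particular $\tau_j\le r_{j+1}^\kappa$ for large $j$. Since $\lambda_j\ge r_j^{\kappa_1}$, their exceptional sets satisfy $|E^j|\to0$ by (\ref{eqn:E}).

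Suppose that $\limsup E^j$ has measure $c>0$. Then there are finite intervals of indices, tending to infinity, over which the union of the $E^j$ has measure between $c/4$ and $c/2$. This contradicts Lemma \ref{lem:majority}. Hence almost every $y$ belongs to, and is a density point of, a set $X'=X\setminus\bigcup_{j\ge j_0}E^j$.

Let $P_j$ be the polynomial $P_y$ of the $j$th stage. By (\ref{eqn:near}), $|\phi-P_j|\le2r_{j+1}^\kappa$ on $X'\cap B(y,r_j/2)$ for large $j$. The Remez inequality on $B(y,r_{j+1}/2)$ gives $D^l(P_{j+1}-P_j)(y)=O(r_{j+1}^{\kappa-l})$ for $l\le k$. So $P_j$ converges to a polynomial $Q_y$, and $Q_y-P_j$ obeys the same bound. For $z\in X'$ near $y$, choose $j$ with $r_{j+1}\le2|z-y|<r_j$. These estimates give $|\phi(z)-Q_y(z)|=O(|z-y|^\kappa)$.
\end{proof}

\subsection{H\"older estimates}

For small $r$, say $r\le r_0$, put
\[
a(r)=\inf\{\lambda>0:b(r,\lambda)\le\delta_1\}.
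\]
This function is bounded, and it tends to zero with $r$ because $\phi$ is measurable.

\begin{lem}\label{lem:holder}
There is $\theta>0$ with $a(r)=O(r^\theta)$. If $k\ge1$, any $\theta<k$ will do.
\end{lem}

\begin{proof}
For $k\ge1$ this follows from the induction hypothesis. Let $k=0$. It is enough to find $K_0$ such that $a(r/K)\le\frac12\max(a(r),r)$ for all small $r$ and all $K\ge K_0$, since we can then iterate. So let $r_i\to0$, $K_i\to\infty$ and $\lambda_i=\max(a(r_i),r_i)$. It suffices to show that $b(r_i/K_i,\lambda_i/2)\to0$ along a subsequence.

For $\xi\in W$ put $f_{i,\xi}=1_X\exp(\sqrt{-1}\,\xi\cdot\phi/\lambda_i)$. The measures $|\widehat f_{i,\xi}(\zeta)|^2e^{-|\xi|^2}d\zeta\,d\xi$ have bounded mass. So we can choose $\rho_i\in[K_i^{-2/3}r_i,K_i^{-1/3}r_i]$ and $N_i\to\infty$ such that the region $N_i^{-1}\le\rho_i|\zeta|\le N_i$ has mass $o(1)$. By Plancherel's theorem, for every ellipsoid $U\subset V$, centered or not,
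\begin{equation}\label{eqn:shape}
\av_{y+\rho_iU}f_{i,\xi}-\av_{B(y,\rho_i)}f_{i,\xi}\to0\quad\text{in }L^2(e^{-|\xi|^2}dy\,d\xi).
\end{equation}
By a finite net argument, $U$ may depend on $y$ within a compact family.

Let $\nu_i(y)$ be the law of $(\phi(z)-\phi(y))/\lambda_i$, for $z$ uniform in $X\cap B(y,\rho_i)$. By Lemma \ref{lem:improve}, $b(3\rho_i,K_i'\lambda_i)\to0$ for every $K_i'\to\infty$. So these increments are tight, and hence so are the laws of the maps $\nu_i$ in the space of probability measures on $W$. For $y,z\in D_g$ with $\phi(z)-\phi(y)=O(\lambda_i)$ we have
\[
\phi(gz)-\phi(gy)=Dh_g(\phi(y))\,(\phi(z)-\phi(y))+o(\lambda_i).
\]
The set $gB(y,\rho_i)$ is asymptotically an ellipsoid, which by (\ref{eqn:shape}) may be replaced by $B(gy,\rho_i)$. Thus $(\nu_i)$ is almost equivariant. Let $(m_x)$ be a limit.

The barycenters of the $m_x$ form an equivariant family of probability measures on $W$. Let $\xi$ be drawn from the barycenter at $x_0$, independently of the path. Then the law of $\beta_n\xi$ does not depend on $n$, so the exponent of $\xi$ is almost surely nonpositive. Therefore $m_x$-almost every measure is carried by $F_x$. Lemma \ref{lem:nonrandom}, with $\cY$ the space of probability measures on $\bbR^{q'}$, shows that $\nu_i(y)$ converges in measure to some $\nu(y)$.

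Write $\widehat\nu$ for the characteristic function. For fixed $v$ and $z=y+\rho_iv$, (\ref{eqn:shape}) gives, in measure,
\[
\widehat{\nu_i(z)}(\xi)\,e^{\sqrt{-1}\,\xi\cdot(\phi(z)-\phi(y))/\lambda_i}=\widehat{\nu_i(y)}(\xi)+o(1).
\]
Both $\nu_i(z)$ and $\nu_i(y)$ tend to $\nu(y)$ in measure. Averaging over $|v|\le1$, we get $\widehat{\nu(y)}{}^2=\widehat{\nu(y)}$. By continuity $\widehat{\nu(y)}=1$, so $\nu(y)$ is the point mass at $0$. Hence $b(\rho_i,\lambda_i/2)\to0$, and (\ref{eqn:mono}) finishes the proof.
\end{proof}

\subsection{$C^k$ estimates}

\begin{lem}\label{lem:Ck}
For every $\kappa\in(k,k+1)$ we have $a(r)=O(r^\kappa)$.
\end{lem}

\begin{proof}
Suppose not, and take $\theta<\kappa$ as in Lemma \ref{lem:holder}.

\emph{Step 1: choice of scales.} The numbers
\[
M_i=\sup_{r\le r_0}\frac{a(r)}{r^\kappa+r^\theta/i}
\]
are finite and tend to infinity. Choose $r_i$ at which the quotient is at least $M_i/2$, and put $\lambda_i=a(r_i)$. Then $\lambda_i/r_i^\kappa\to\infty$, so $r_i\to0$, and $(r_i,\lambda_i)$ is admissible by Lemma \ref{lem:holder}. Moreover
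\[
a(\rho r_i)\le2\lambda_i\max(\rho^\theta,\rho^\kappa)\quad\text{whenever }\rho r_i\le r_0 .
\]
Fix $\kappa'\in(\kappa,k+1)$ and put $\omega(\rho)=\max(\rho^{\theta/2},\rho^{\kappa'})$. We claim that
\begin{equation}\label{eqn:eps}
\epsilon(\rho):=\limsup_{i\to\infty}b(\rho r_i,\omega(\rho)\lambda_i)\to0\quad\text{as }|\log\rho|\to\infty .
\end{equation}
Indeed, let $K_j=|\log\rho_j|\to\infty$, and let $i=i_j$ grow fast enough. The pairs
\[
\big(K_j\rho_jr_i,\ 3K_j^\kappa\max(\rho_j^\theta,\rho_j^\kappa)\lambda_i\big)
\]
are admissible and have $b\le\delta_1$. Lemma \ref{lem:improve} gives $b(\rho_jr_i,\omega(\rho_j)\lambda_i)\to0$, as required.

\emph{Step 2: magnification.} Let $L^0(V,W)$ be the space of measurable maps with local convergence in measure, and let $\cZ=L^0(V,W)/\cP$. It is Polish, and $(\alpha,\beta)$ acts on it by $u\mapsto\beta\circ u\circ\alpha^{-1}$. Let $Z_i(y)$ be the class of
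\[
v\mapsto\phi(y+r_iv)/\lambda_i .
\]

The laws of the $Z_i$ are tight. To see this, fix a ball in $V$. Apply (\ref{eqn:eps}) with large $\rho$, followed by (\ref{eqn:mono}). For most $y$, some representative of $Z_i(y)$ is then bounded by a fixed constant on most of the ball. By (\ref{eqn:eps}) with small $\rho$, it is close in measure to a polynomial on most cubes of a fixed fine grid. The Remez inequality bounds these polynomials on most cubes. So, with probability as close to $1$ as we wish, $Z_i(y)$ is as close as we wish to a compact set of piecewise polynomial maps.

The sequence is also almost equivariant. On a fixed ball write $\phi(y+r_iv)=P_i(y+r_iv)+\lambda_iu_i(v)$, with $u_i$ the representative above. By Lemma \ref{lem:transport}, in measure,
\[
\phi(g(y+r_iv))=P_i^g(g(y+r_iv))+\lambda_iDh_g(\phi(y))u_i(v)+o(\lambda_i).
\]
The maps $v\mapsto(g(y+r_iv)-gy)/r_i$ converge to $Dg(y)$ in $C^1$ on bounded sets. Composition with them converges uniformly on compact subsets of $L^0$, and the assertion follows.

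Let $(m_x)$ be a limit. It is not concentrated at $0$, because $b(r_i,\lambda_i/2)>\delta_1$. Since $Z_i(y+r_iv)$ is a translate of $Z_i(y)$, almost every $m_x$ is invariant under the translations of $V$. Let $\epsilon_x(\rho)$ be the $m_x$-mean of the infimum, over $P\in\cP$, of the proportion of $B(0,\rho)$ where $|u-P|>2\omega(\rho)$. Passing to the limit gives
\begin{equation}\label{eqn:epsx}
\int_X\epsilon_x(\rho)\,dx\le\epsilon(\rho).
\end{equation}
We shall reach a contradiction by showing that $u=0$ almost surely.

Write $\Delta_vu=u(\cdot+v)-u$. For a subspace $E\subset V$, let $I_E$ be the ideal generated by the $\Delta_v$, $v\in E$, in the group algebra of $V$. Note that $I_{E+E'}=I_E+I_{E'}$. For $\Delta\in I_V^{k+1}$, the function $\Delta u$ is well defined and stationary under $m_x$. So $\Delta u(w)$ has the same law for almost every $w$. We call this the law of the \emph{value} of $\Delta u$.

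Suppose that $\Delta$ is a product of $l$ differences, of which $k+1$ are along vectors of length at most $\rho/(2k+2)$. Then the value of $\Delta u$ satisfies
\begin{equation}\label{eqn:diff}
\Prob_{m_x}\big(|\Delta u|>C_l\,\omega(\rho)\big)\le C_l\,\epsilon_x(\rho).
\end{equation}
For $l=k+1$, take $w$ uniform in $B(0,\rho/2)$. The general case follows by stationarity.

\emph{Step 3: the contracted directions.} By (\ref{eqn:eps}) and (\ref{eqn:epsx}) there is a sequence of times $n\to\infty$ along which, for almost every path,
\[
\epsilon_{x_{\pm n}}(e^{\eta n})\to0\quad\text{for all rational }\eta\ne0 .
\]
Fix such a path. Let $v_0,\dots,v_k\in E^s$ and $v'_0,\dots,v'_k\in E^{cu}$, and let $\xi$ be the value of
$\Delta_{v_0}\cdots\Delta_{v_k}\Delta_{v'_0}\cdots\Delta_{v'_k}u$ under $m_{x_0}$. By equivariance, $\beta_n\xi$ is distributed as the value under $m_{x_n}$ of the difference along the vectors $\alpha_nv_j$, $\alpha_nv'_j$.

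The vectors $\alpha_nv_j$ decay exponentially. By (\ref{eqn:diff}), there is $c>0$ such that $|\beta_n\xi|\le e^{-cn}$ with probability tending to $1$ along our sequence of times. The vectors $\alpha_{-n}v_j'$ grow at most subexponentially. In the same way, $|\beta_{-n}\xi|\le e^{\eta n}$ with probability tending to $1$, for every $\eta>0$. Thus $\xi$ lies almost surely in both summands of the Oseledets splitting of $W$, and $\xi=0$.

Hence $I_{E^s}^{k+1}I_{E^{cu}}^{k+1}$ annihilates $u$, for almost every $x$ and almost every pair consisting of a future and an independent past. By Lemma \ref{lem:bundles}, we can choose at most $d$ futures whose spaces $E^s$ span $H_x$, and at most $d$ pasts whose spaces $E^{cu}$ span $V$, so that all pairs have this property. Put $l=dk+1$. The pigeonhole principle shows that $I_{H_x}^lI_V^l$ annihilates $u$.

If $f$ is a stationary random function with $\Delta_v^2f=0$, then the values of $j\Delta_vf=f(\cdot+jv)-f$ are tight as $j\to\infty$, so $\Delta_vf=0$. Applying this repeatedly, we conclude that
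\begin{equation}\label{eqn:H}
I_{H_x}I_V^{l}\ \text{ annihilates }u .
\end{equation}

\emph{Step 4: the remaining directions.} By (\ref{eqn:H}), the function
\[
\Phi(w,v_0,\dots,v_l)=\Delta_{v_0}\cdots\Delta_{v_l}u(w)
\]
descends to a measurable function on $(V/H_x)^{l+2}$. It takes its values in $F_x$. Indeed, fix the $v_j$ and let $\xi$ be its value. In computing the law of $\beta_n\xi$, we may replace each $\alpha_nv_j$ by its shortest representative modulo $H_{x_n}$. This has length at most $e^{o(n)}$ by Lemma \ref{lem:bundles}. By (\ref{eqn:diff}), for almost every path the exponent of $\xi$ is almost surely nonpositive. Fubini's theorem gives $\xi\in F_x$.

In the chosen frames, $\Phi$ is therefore an equivariant map with values in $\cY=L^0((\bbR^q)^{l+2},\bbR^{q'})$. By Lemma \ref{lem:nonrandom}, it is almost surely determined by $x$. Its law is invariant under translation of $w$, so it does not depend on $w$. Thus almost surely all differences of order $l+1$ of $u$ are constant functions. The constants are additive and continuous in each $v_j$, hence multilinear. Subtracting a homogeneous polynomial and repeating, we find that $u$ is a polynomial.

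Now let $\rho\to\infty$ in (\ref{eqn:epsx}). Since $\kappa'<k+1$, the Remez inequality shows that the degree of $u$ is almost surely at most $k$. So $u=0$ in $\cZ$, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $k<\kappa<\kappa'<k+1$. Apply Lemma \ref{lem:Ck} with $\kappa'$ at the radius $r|\log r|$, and then Lemma \ref{lem:improve}. This gives $b(r,r^\kappa)\to0$. Now apply Lemma \ref{lem:ae}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cG$ be strongly ergodic. By Proposition \ref{prop:step}, $(\mathrm T_l)$ holds for every integer $l\geq 1$. A theorem of Liu and Tai \cite{LT} states that a measurable function with $(\mathrm T_l)$ agrees with a $C^l$ function outside a set of arbitrarily small measure. So there are $C^l$ maps $\phi_l$ which all agree with $\phi$ on one set of positive measure. Let $X'$ be a compact set of positive measure consisting of density points of that set and contained in it. On $X'$ the jets of the $\phi_l$ agree to every order at which they are defined. They form a Whitney field of class $C^\infty$, so $\phi|_{X'}$ extends to a $C^\infty$ map \cite{Whitney}. By ergodicity, almost all of the original domain of $\phi$ is covered by countably many sets on which $\phi=h\circ\phi|_{X'}\circ g$ for bisections $g,h$. Hence $\phi$ is piecewise smooth.

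For the converse we use the construction of Jones and Schmidt \cite{JS}. Let $\cG$ be ergodic, and let $A_i$ be asymptotically invariant with $\mu(A_i)\to c\in(0,1)$. Weak limits of $1_{A_i}$ are invariant, so $1_{A_i}\to c$ weakly. Fix a coordinate cube, and pass to a subsequence with two properties. First, for almost every $x$ and every $y$ in its orbit, $1_{A_i}(x)=1_{A_i}(y)$ for large $i$. Second, $A_i$ and its complement each fill a proportion at least $\frac12\min(c,1-c)$ of every cell of the grid of mesh $9^{-i}$ in the cube. Then
\[
\phi=\sum_i2\cdot3^{-i}\,1_{A_i}
\]
is an orbit map to the action of $\mathbb Q$ on $\bbR$ by translations. Any subset of positive measure of the cube contains, for large $i$, points $x\in A_i$ and $y\notin A_i$ in one cell. They satisfy $|x-y|\le\sqrt d\,9^{-i}$ and $|\phi(x)-\phi(y)|\ge3^{-i}$. So $\phi$ is not Lipschitz on any such subset, and it is not piecewise smooth.
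\end{proof}

\section{Proof of the applications}

\subsection{Orbit equivalences and trivial orbit maps}

\begin{proof}[Proof of Corollary \ref{cor:OE}]
Strong ergodicity is invariant under stable orbit equivalence. So both the map and its inverse are piecewise smooth. By the chain rule at density points of the pieces, their derivatives are inverse to each other almost everywhere. Apply the inverse function theorem. The last assertion follows by differentiating $\phi\circ g=h_g\circ\phi$ at density points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Choose $X_0$ in a compact set on which $\phi$ agrees with a smooth map, and use Section 3 with $k=0$. All derivatives of positive order of this smooth map vanish almost everywhere on $X$. Hence $a(r)=O(r^l)$ for every $l$. If $\phi$ is constant on a set of positive measure, the first assertion follows from ergodicity. Otherwise $a(r)>0$ for all small $r$, so there are $r_i\to0$ with $a(2r_i)/a(r_i)\to\infty$. We show that this is impossible.

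Put $e_i(y;v,v')=|\phi(y+r_iv)-\phi(y+r_iv')|$. By the pigeonhole principle we can choose $\lambda_i$ and $N_i\to\infty$ such that $\lambda_i/a(r_i)\to\infty$, $2\lambda_i<a(2r_i)$, and the indicator of $\{\lambda_i/N_i\le e_i\le N_i\lambda_i\}$ tends to zero locally in measure. Let $Z_i(y)\in L^0(V\times V,\bbR)$ be the indicator of $\{e_i>\lambda_i\}$. By Lemma \ref{lem:improve},
\begin{equation}\label{eqn:cells}
\lim_{\rho\to0}\limsup_{i\to\infty}b(\rho r_i,\lambda_i/8)=0 .
\end{equation}
So $Z_i(y)$ is nearly constant on most products of two small cubes, and the laws are tight. The maps $h_g^{\pm1}$ are locally Lipschitz, so the choice of $\lambda_i$ makes the sequence almost equivariant. Here $GL(W)$ acts trivially.

Under a limit $m_x$, the function $u$ is symmetric, takes the values $0$ and $1$, and satisfies the triangle inequality almost everywhere. By (\ref{eqn:cells}), for almost every $v$ the set $\{u(v,\cdot)=0\}$ has positive measure. Thus $u$ describes a partition of $V$, modulo null sets, into sets of positive measure. Its law is translation invariant. Let $p_x(v)$ be the probability that $w$ and $w+v$ lie in different parts. This function is subadditive and continuous, it vanishes at $0$, and $p_{x_0}(v)=p_{x_n}(\alpha_nv)$. So it vanishes on $E^s$, and hence on $H_x$.

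The partition therefore descends to $V/H_x$. By Lemma \ref{lem:nonrandom} it is determined by $x$, so it is itself translation invariant. Then $p_x$ takes only the values $0$ and $1$, and by continuity $p_x=0$. Hence $Z_i\to0$ in measure and $b(2r_i,2\lambda_i)\to0$. This contradicts $2\lambda_i<a(2r_i)$.

The second assertion follows because $\ker D\phi$ is an invariant subbundle. (First extend $\phi$ to $M$ by a retraction along the orbits.) It applies to $SL_d(\bbZ)$ acting on $\mathbb T^d$, $d\ge2$. Indeed, an invariant subbundle would give an invariant probability measure on a Grassmannian, and there is none by Furstenberg's lemma \cite[Section 3.2]{Zimmer}. A Borel reduction is an orbit map for which the preimage of each orbit is countable. So for $d>\dim N$ the orbit relation of this action is not Borel reducible to that of $\cH$.
\end{proof}

\subsection{Invariant metrics}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
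The invariant metric $\sigma$ is an orbit map to the bundle of inner products on $TM$. By Theorem \ref{thm:main} we can choose $X_0$ on which $\sigma$ agrees with a smooth metric $\sigma_0$. Take $X$ and $S$ from Lemma \ref{lem:gap}. After a null set is removed, $g^*\sigma_0-\sigma_0$ vanishes to infinite order at every point of $D_g$. Balls now refer to $\sigma_0$. Let $o$ be a density point of $X$.

We use one standard fact. If $w^*\sigma_0-\sigma_0$ is small in $C^l$, then the derivatives of $w$ up to order $l+1$ are bounded. This follows from the transformation rule for Christoffel symbols.

Let $\rho$ be small and $z\in B(o,\rho)$. The sets $X\cap B(z,\rho/10)$ and $X\cap B(o,\rho/10)$ have measure at least $c\rho^d$. By the spectral gap, some path $x_0,\dots,x_n$ with $n\le C\log(1/\rho)$ leads from the first to the second. Let $w_j$ be the composition of its first $j$ bisections. We have
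\[
w_{j+1}^*\sigma_0-w_j^*\sigma_0=w_j^*(g^*\sigma_0-\sigma_0),
\]
and $g^*\sigma_0-\sigma_0$ is $O(\rho^2)$ in every $C^l$ norm on $B(x_j,3\rho)$. Induction on $j$, using the fact above, shows that $w_j$ is defined on $B(z,\rho)$ and maps it into $B(x_j,3\rho)$. It also shows that $w=w_n$ satisfies
\begin{equation}\label{eqn:w}
w(z)\in B(o,\rho/2),\qquad\|w^*\sigma_0-\sigma_0\|_{C^l(B(z,\rho))}\le\rho\quad\text{if }\rho\le\rho(l).
\end{equation}

Fix a small $\rho_0$ and put $\rho_j=2^{-j}\rho_0$. Starting from any $z\in B(o,\rho_0)$, apply this construction repeatedly. We get compositions of bisections $W_j$ which are $2$-bi-Lipschitz on $B(z,\rho_j/2)$ and send $z$ into $B(o,\rho_j)$. The metrics $W_j^*\sigma_0$ are bounded in each $C^l$ on these balls, uniformly in $z$ and $j$. Indeed, for given $l$, the same induction and (\ref{eqn:w}) control the composition of all factors after some index $j(l)$, because $\sum\rho_j<\infty$. The earlier factors form a word of bounded length in $S$.

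By invariance, $\sigma=W_j^*\sigma_0$ almost everywhere on $W_j^{-1}X$. Since $o$ is a density point of $X$, this set fills a proportion $1-o(1)$ of $B(z,\rho_j/2)$, uniformly in $z$. So on most of this ball $\sigma$ is within $C_l\rho_j^l$ of a polynomial of degree less than $l$. Compare these polynomials by the Remez inequality, for consecutive $j$ and for centers at distance at most $\rho_j/8$. They converge to a Whitney field of class $C^{l-1}$ on the open ball $B(o,\rho_0)$. The resulting function equals $\sigma$ at points of approximate continuity, and it is at least $\sigma_0/4$. As $l$ is arbitrary, $\sigma$ agrees almost everywhere with a smooth metric on this ball.

Let $U$ be the set of points which have a neighborhood with this property. It is open, invariant and nonempty. So it has full measure, and it contains every dense orbit.

Finally, suppose that a group acts on the connected manifold $M$ and preserves a finite smooth volume. Let $U_0$ be a component of $U$. Its stabilizer acts on it ergodically by isometries, and so has a dense orbit. The orbits of the isometry group of $U_0$ are closed, so $U_0$ is homogeneous. By ergodicity its Riemannian volume is a constant multiple of the invariant volume, and is therefore finite. A homogeneous Riemannian manifold of finite volume is compact. Hence $U_0$ is open and closed in $M$, and $U_0=M$.
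\end{proof}

\end{document}
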